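# Optimal Dimension-Free Bounds for Exact versus Approximate Representations in the De Morgan Basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chattopadhyay, Dahiya and Lovett proved that a total Boolean function on $n$ variables that is approximated by $2^d$ De Morgan monomials has at most $n^{O(d^2)}$ monomials in its exact representation. We remove the ambient dimension from this theorem. For every $k$, such a function has at most $(2+k/d^2)^{O(d^2)}$ monomials of degree at most $k$, and the same bound holds for their $\ell_1$ norm.

A refinement of this bound, together with a matching construction, determines the largest possible log-sparsity up to a constant factor, for every number of variables and every approximate sparsity. We also lower the exponent relating AND-decision tree depth to log approximate sparsity from 6 to 4, and the exponent in the log-rank theorem for AND-functions from 5 to 3.

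The main proof uses an adaptive restriction that charges each variable according to how rarely it occurs among the remaining monomials.

## 1 Introduction

Every $f:\{0,1\}^n\to\{0,1\}$ has a unique expansion $f=\sum_S a_Sx_S$ in the De Morgan basis $x_S=\prod_{i\in S}x_i$. Its *sparsity* $\mathrm{spar}(f)$ is the number of nonzero coefficients. Its *approximate sparsity* $\widetilde{\mathrm{spar}}(f)$ is the least sparsity of a polynomial within $1/3$ of $f$ at every point.

For degree, exact and approximate representations are polynomially related [NS94], and the optimal relation is quadratic [Hua19, ABKRT21]. Chattopadhyay, Dahiya and Lovett [CDL25] proved the counterpart for sparsity:

$$\log \mathrm{spar}(f)=O\big(\log^2\widetilde{\mathrm{spar}}(f)\cdot\log n\big).\tag{1}$$

They showed that the exponent 2 is necessary and that the factor $\log n$ cannot simply be deleted. Their examples leave a polylogarithmic gap in $n$.

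We show that this factor is governed by the degree of the monomials being counted, and we find its optimal form. Let $\mathrm{spar}_{\le k}(f)$ be the number of monomials of $f$ of degree at most $k$.

**Theorem 1.1 (Main Theorem).** *Let $f$ be a total Boolean function on any number of variables, let $k\ge2$, and put $L=\log\big(2+\widetilde{\mathrm{spar}}(f)/\log k\big)$. Then*

$$\log \mathrm{spar}_{\le k}(f)=O\Big(L^2\log\big(2+k/L^2\big)\Big).$$

*In particular, with $d=\log(2+\widetilde{\mathrm{spar}}(f))$,*

$$\log\mathrm{spar}(f)=O\Big(d^2\log\big(2+\deg(f)/d^2\big)\Big).$$

Since $\deg(f)\le n$, this implies (1). The case $k=n$ is optimal for all values of the parameters.

**Theorem 1.2.** *For $n,s\ge3$, let $E(n,s)$ be the maximum of $\log\mathrm{spar}(f)$ over Boolean functions on $n$ variables with $\widetilde{\mathrm{spar}}(f)\le s$. Put $L=\log(2+s/\log n)$. Then*

$$E(n,s)=\begin{cases}\Theta(s)& s\le\log n,\\[2pt] \Theta\big(L^2\log(2+n/L^2)\big)&\log n\le s\le 2^{\sqrt n},\\[2pt] \Theta(n)& s\ge 2^{\sqrt n}.\end{cases}$$

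**Remark 1.3.** The gain over (1) can be polynomial. Example 3.8 gives functions with $\log\mathrm{spar}(f)=\Theta(m)$ for which Theorem 1.1 yields $O(m)$, while the right side of (1) is $\Omega(m^{3/2})$.

There is also a gain in terms of $n$ alone. Sparsity $2^{\Omega(n)}$ now forces approximate sparsity $2^{\Omega(\sqrt n)}$, where (1) gives $2^{\Omega(\sqrt{n/\log n})}$. On the other hand, Theorem 1.2 shows that for $(\log n)^{1+\varepsilon}\le s\le 2^{n^{1/2-\varepsilon}}$, no bound depending only on $n$ and $s$ beats (1) by more than a constant factor.

Sparsity is closely tied to decision trees whose queries are ANDs of variables. Let $\mathrm D^{\wedge dt}(f)$ be the least depth of such a tree for $f$. Knop, Lovett, McGuire and Yuan [KLMY21] proved $\mathrm D^{\wedge dt}(f)=O(\log^5\mathrm{spar}(f)\log n)$. In terms of $\log\widetilde{\mathrm{spar}}(f)$, the bound in [CDL25] has exponent 6. We improve both exponents.

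**Theorem 1.4.** *Let $f$ be a total Boolean function on $n\ge2$ variables and let $d=\log(2+\widetilde{\mathrm{spar}}(f))$. Then*

*(a) $\mathrm D^{\wedge dt}(f)=O\big(d^4\log(2+\deg(f)/d^2)\log n\big)$;*

*(b) $\mathrm D^{\wedge dt}(f)=O\big(\log^3(2+\mathrm{spar}(f))\log n\big)$.*

The exponent in (a) matches the one known for ordinary decision trees and approximate degree [ABKRT21]. The matrix $f(x\wedge y)$ has rank $R=\mathrm{spar}(f)$ [BdW01], and two players can evaluate an AND query with two bits. So (b) gives a deterministic protocol for $f(x\wedge y)$ of cost $O(\log^3(2+R)\log n)$.

Our last result concerns the $\ell_1$ norm. Let $\mathrm{wt}_{\le k}(f)=\sum_{|S|\le k}|a_S|$, and let $\widetilde{\mathrm{wt}}(f)$ be the least $\ell_1$ norm of the coefficients of a $1/3$-approximating polynomial.

**Theorem 1.5.** *Let $f$ be a total Boolean function and put $d=\log\big(2+\min\{\widetilde{\mathrm{spar}}(f),\widetilde{\mathrm{wt}}(f)\}\big)$. For every $k\ge1$,*

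$$\log\mathrm{wt}_{\le k}(f)=O\Big(d^2\log\big(2+k/d^2\big)\Big).$$

*This is optimal up to a constant factor for all large $d$ and all $k\ge d^2$.*

The case $k=n$ implies the $\ell_1$ theorem of [CDL25].

### 1.1 Our Method

We keep the plan of [CDL25]. An adaptive random restriction leaves $f$ with full degree while lowering the degree of an approximator, and the quadratic bound for degree then limits the number of free variables. In that paper a variable is fixed deterministically if this loses at most a $1/n$ fraction of the weight, and otherwise a fair coin is tossed. Each toss may lose a factor of order $n$, which produces the $\log n$ in (1).

We make three changes.

1. **Rare variables are expensive.** A variable occurring in a fraction $p\le1/2$ of the monomials survives with probability $p$ and then has cost $\log(1/p)$. Monomials of the approximator with large total cost rarely survive. The quadratic bound for degree extends to costs, so rare variables cause no logarithmic loss.

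2. **Degree is discounted.** A monomial of degree $j$ gets mass $(1-\beta)^j$. Removing a variable that occurs in nearly all monomials then does not decrease the total mass. The number of such steps, and with it $n$, drops out of the analysis.

3. **Dangerous monomials are settled.** When a monomial of the approximator is about to become too expensive, we condition on whether it survives. This loses at most one bit, and it is responsible for the division by $\log k$ in the definition of $L$.

Theorem 1.4 needs one further ingredient, a switching lemma for overlapping sensitive blocks.

### 1.2 Other Related Work

The later paper [CDL26] organizes the method of [CDL25] around restriction trees and extends it to generalized monomials. Bhattacharya, Byramji, Chattopadhyay, Dahiya and Lovett [BBCDL26] bound $\log\mathrm{spar}(f)$ by $O(\log^3\widetilde\gamma_2\cdot\log n)$, where $\widetilde\gamma_2$ is the approximate factorization norm of $f(x\wedge y)$. Their hypothesis is weaker than ours and their exponent is larger. We do not improve that theorem. To our knowledge, (1) was the best bound in terms of approximate sparsity, and 5 was the best log-rank exponent for AND-functions.

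The greedy tree in Section 3.4 is from [KLMY21]. That paper bounds fractional monotone block sensitivity by $O(\log^4\mathrm{spar}(f))$, passing through the integral measure; see [BJKM24] for further study of these measures. Our Claim 3.9 bounds it directly by $O(\log^2\widetilde{\mathrm{spar}}(f))$. This parallels the bound on fractional block sensitivity by the square of approximate degree [KT16], and the proof counts paths in the manner of switching lemmas [Hås86].

The construction for Theorem 1.2 combines the threshold example of [CDL25] with Chebyshev approximation [NS94] and coefficient sampling [BS92, Gro97].

## 2 Preliminaries

Logarithms are base 2, and implied constants are absolute. We identify inputs with subsets of $[n]$, and polynomials with their multilinear reductions. We write $\mathcal M(f)=\{S:a_S\ne0\}$, and $\mathrm{wt}(Q)$ for the $\ell_1$ norm of the coefficients of $Q$. We assume $f\not\equiv0$, since otherwise the upper bounds are trivial. The sensitivity $\mathrm s(h)$ is the maximum, over inputs, of the number of single-bit flips that change $h$.

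**Theorem 2.1** ([ABKRT21] for degree, [NS94] for sensitivity). *There is a constant $C_0$ with the following property. If a polynomial of degree at most $t$ approximates a total Boolean function $h$ within $0.4$ at every point, then $\deg(h)\le C_0t^2$ and $\mathrm s(h)\le C_0t^2$.*

These results are usually stated for error $1/3$. Composing with a fixed univariate polynomial reduces error $0.4$ to $1/3$ and multiplies the degree by a constant.

A function of the variables in $F$ has *full degree* if its coefficient of $x_F$ is nonzero.

**Observation 2.2.** *If $h$ has full degree on $F$ and $J\subseteq F$, then some assignment to $F\setminus J$ leaves a function of full degree on $J$.*

*Proof.* View the coefficient of $x_J$ as a multilinear polynomial in the variables of $F\setminus J$. It is nonzero, so it is nonzero at some Boolean point. ∎

We also use two elementary facts. For fixed $k>0$, the function $x\mapsto x\log(2+k/x)$ is increasing on $x>0$. For $0\le q\le1/2$,

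$$\log\frac1{1-q}\le2q.\tag{2}$$

## 3 Sparsity vs. Approximate Sparsity

We prove the following inequality, from which Theorem 1.1 follows by choosing parameters.

**Theorem 3.1.** *Let $f$ be a Boolean function with $\widetilde{\mathrm{spar}}(f)=s$. For all $0<\beta\le1/2$ and $\tau\ge1$,*

$$\log\sum_{A\in\mathcal M(f)}(1-\beta)^{|A|}\ \le\ \frac{2s}{\tau}+4C_0\log^2\tau\cdot\log\frac4\beta .$$

**Proof Overview.** We select a random monomial $M$ of $f$ one variable at a time, assigning costs to its variables along the way. The left side of the inequality is at most the expected loss from settling, plus $\log(4/\beta)$ times the expected cost of $M$. Settling ensures that every monomial of the approximator inside $M$ has cost at most $\log\tau$. Theorem 2.1 then bounds the cost of $M$ by $4C_0\log^2\tau$.

**Definition 3.2 (Priced restriction).** A *priced restriction* for $f$ is a set $M\subseteq[n]$ with costs $c_i\in\{0\}\cup[1,\infty)$, where $c_i=0$ for $i\notin M$, satisfying the following condition. Let $F=\{i:c_i>0\}$. Setting the variables outside $M$ to 0, and those in $M\setminus F$ to suitable constants, leaves a function of full degree on $F$. We write $c(S)=\sum_{i\in S}c_i$.

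**Organization of this section.** Section 3.1 analyzes the process and Section 3.2 proves Theorems 3.1 and 1.1. Sections 3.3 and 3.4 prove Theorems 1.2 and 1.4.

### 3.1 The Restriction Process and Its Properties

Fix $\beta\in(0,1/2]$ and put $r=1-\beta$. For $p\in[0,1]$ define

$$\pi(p)=\begin{cases}1&p\ge1-\beta/2,\\ \min\{p,1/2\}&\text{otherwise.}\end{cases}$$

A *toss at frequency $p$* for the variable $i$ works as follows, with $\pi=\pi(p)$.

- With probability $\pi$ it *keeps* $i$, and sets $c_i=\log(1/\pi)$ and $\xi_i=1/\pi$.
- Otherwise it *drops* $i$, and sets $c_i=\xi_i=0$.

Thus $c_i\in\{0\}\cup[1,\infty)$ and $\mathbb E\,\xi_i\le1$.

**Claim 3.3.** *If $p<1-\beta/2$ and $\pi=\pi(p)$, then, with the convention $0\log(1/0)=0$,*

$$\pi\log\frac1p+(1-\pi)\log\frac1{1-p}\ \le\ \log\frac4\beta\cdot\mathbb E\,c_i .$$

*Proof.* If $p\le1/2$, then $\mathbb E\,c_i=p\log(1/p)\ge p$. By (2), the left side is at most $p\log(1/p)+2p\le3\,\mathbb E\,c_i$, and $\log(4/\beta)\ge3$.

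If $p>1/2$, then $\pi=\mathbb E\,c_i=1/2$. The left side is at most $\frac12+\frac12\log(2/\beta)=\frac12\log(4/\beta)$. ∎

Now fix a $1/3$-approximator $Q$ of $f$ with $s$ monomials, and fix $\tau\ge1$. The process maintains a family $\mathcal F\subseteq\mathcal M(f)$. The notation $\Pr_{\mathcal F}$ refers to choosing $A\in\mathcal F$ with probability proportional to $r^{|A|}$.

> **Algorithm 1.** Start with $\mathcal F=\mathcal M(f)$. Each monomial $S$ of $Q$ is initially *unsettled* and has a counter $Y_S=1$. For $i=1,\dots,n$, perform the two steps below. Throughout, $p=\Pr_{\mathcal F}[i\in A]$ and $\pi=\pi(p)$ refer to the current family.
>
> **(a) Settle.** While $0<\pi<1$ and some unsettled $S\ni i$ has $Y_S>\tau\pi$:
> - Let $q=\Pr_{\mathcal F}[S\subseteq A]$.
> - If $q>1/2$, retain only the members of $\mathcal F$ that contain $S$. Otherwise retain only those that do not.
> - Mark $S$ as settled.
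>
> **(b) Toss.** Toss for $i$ at frequency $p$. If $i$ is kept, retain only the members of $\mathcal F$ that contain $i$. Otherwise retain only those that do not. Multiply $Y_S$ by $\xi_i$ for every unsettled $S\ni i$.
>
> Output the set $M$ of kept variables and the costs $c$.

Each monomial of $Q$ is settled at most once, so the loops terminate. The family never becomes empty: step (a) retains at least half of the probability, and step (b) keeps $i$ only if $p>0$ and drops it only if $p<1$.

At the end $\mathcal F=\{M\}$, so $a_M\neq0$. Setting the variables outside $M$ to 0 therefore leaves a function of full degree on $M$. By Observation 2.2, the output is a priced restriction for $f$.

**Claim 3.4.** *In every run, each monomial $S$ of $Q$ with $S\subseteq M$ satisfies $c(S)\le\log\tau$.*

*Proof.* We first check that $Y_S\le\tau$ at all times. This holds initially. The counter can grow only in a toss with $0<\pi<1$, where it is multiplied by $1/\pi$. Step (a) has ensured $Y_S\le\tau\pi$ before such a toss.

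Now suppose $S\subseteq M$. If $S$ is never settled, its final counter is $2^{c(S)}$. If $S$ is settled at stage $i$, the process must have retained the members containing $S$. Every $j\in S$ with $j\ge i$ then has frequency 1 when it is tossed, and so has cost 0. The final counter is again $2^{c(S)}$. ∎

**Claim 3.5.** $\displaystyle\log\sum_{A\in\mathcal M(f)}r^{|A|}\le\frac{2s}\tau+\log\frac4\beta\cdot\mathbb E\,c(M)$.

*Proof.* When the variables $1,\dots,j$ have been tossed, define the mass

$$\mu=\sum_{A\in\mathcal F}r^{|A\setminus[j]|}.$$

All members of $\mathcal F$ agree on $[j]$, so fractions of mass coincide with probabilities under $\Pr_{\mathcal F}$. Initially $\log\mu$ is the left side of the claim, and finally $\log\mu=0$. It suffices to bound the expected total decrease of $\log\mu$.

*Settling.* Suppose $S$ is settled at stage $i$. Since $i\in S$, we have $q\le p$.

- If $q\le1/2$, then by (2) the decrease is at most $2q\le2\min\{p,1/2\}=2\pi$.
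- If $q>1/2$, then $\pi=1/2$ and the decrease is at most $1=2\pi$.

In both cases the decrease is at most $2Y_S/\tau$, and $Y_S$ never changes afterwards. Each counter starts at 1 and is only ever multiplied by factors of conditional expectation at most 1. Its final value therefore has expectation at most 1. Summing over $S$, the expected decrease from settling is at most $2s/\tau$.

*Tossing.* Keeping $i$ multiplies $\mu$ by $p/r$, and dropping it multiplies $\mu$ by $1-p$. If $\pi=1$, then $p/r\ge1$ and nothing is lost. Otherwise $p/r\ge p$, so Claim 3.3 bounds the conditional expected decrease by $\log(4/\beta)$ times the conditional expectation of $c_i$. Summing over $i$ completes the proof. ∎

### 3.2 Putting Everything Together

We first extend the degree bound in Theorem 2.1 to costs. The statement allows a small tail, which is needed in Section 4.

**Claim 3.6.** *Let $(M,c)$ be a priced restriction for $f$, and let $Q=\sum_Sq_Sx_S$ approximate $f$ within $1/3$. If $t\ge0$ satisfies*

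$$\sum_{S\subseteq M,\ c(S)>t}|q_S|\le\frac1{30},$$

*then $c(M)\le4C_0t^2$.*

*Proof.* Delete from $Q$ the terms appearing in this sum. The resulting polynomial $Q'$ approximates $f$ within $11/30<0.4$.

For $j\ge0$ let $F_j=\{i:2^j\le c_i<2^{j+1}\}$. By Definition 3.2 and Observation 2.2, some restriction sets all variables outside $M$ to 0, leaves exactly $F_j$ free, and leaves $f$ with degree $|F_j|$.

A term of $Q'$ surviving this restriction has $S\subseteq M$. Hence $2^j|S\cap F_j|\le c(S)\le t$, and the restriction of $Q'$ has degree at most $t/2^j$. Theorem 2.1 gives $|F_j|\le C_0t^2/4^j$. Therefore

$$c(M)\le\sum_{j\ge0}2^{j+1}|F_j|\le4C_0t^2.\qquad∎$$

*Proof of Theorem 3.1.* By Claims 3.4 and 3.6, every run of Algorithm 1 has $c(M)\le4C_0\log^2\tau$. Substitute this into Claim 3.5. ∎

*Proof of Theorem 1.1.* Let $s=\widetilde{\mathrm{spar}}(f)$. Take $\tau=2+s/\log k$, so that $\log\tau=L\ge1$, and take $\beta=\min\{1/2,L^2/k\}$. By (2), every monomial of degree at most $k$ has $(1-\beta)^{|A|}\ge2^{-2\beta k}$. Theorem 3.1 gives

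$$\log\mathrm{spar}_{\le k}(f)\le2\beta k+\frac{2s}\tau+4C_0L^2\log\frac4\beta .$$

Put $B=L^2\log(2+k/L^2)$. We bound the three terms.

- $2\beta k\le2L^2\le2B$.
- $2s/\tau\le2\log(2+k)\le2B$, because $x\log(2+k/x)$ is increasing and $L^2\ge1$.
- $\log(4/\beta)\le3\log(2+k/L^2)$, so the last term is at most $12C_0B$.

The sum is at most $(4+12C_0)B$. For the second statement, take $k=\max\{2,\deg f\}$ and use $L\le d$ together with the same monotonicity. ∎

### 3.3 Discussion on the Optimality of Our Results

For $b\ge2$, let $\mathrm{Thr}_b(y)=1$ exactly when $y\in\{0,1\}^b$ has at most one zero. This is the threshold example of [CDL25]. Let $F_{m,b}$ be the AND of $m$ copies of $\mathrm{Thr}_b$ on disjoint blocks $x^{(1)},\dots,x^{(m)}$.

**Claim 3.7.** *There is a constant $C_1\ge2$ such that, for all $m\ge1$ and $b\ge2$,*

$$\mathrm{spar}(F_{m,b})=(b+1)^m,\qquad \widetilde{\mathrm{wt}}(F_{m,b})\le2^{C_1\sqrt m},\qquad \widetilde{\mathrm{spar}}(F_{m,b})\le2^{C_1\sqrt m}\log b .$$

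*Proof.* The expansion $\mathrm{Thr}_b=\sum_{|S|=b-1}y_S-(b-1)y_{[b]}$ has $b+1$ terms. Sparsity multiplies over disjoint blocks, which gives the first statement.

**Detecting two zeros.** Choose $N=\lceil36\ln b\rceil$ independent uniform subsets $U_1,\dots,U_N$ of $[b]$. A set *separates* two indices if it contains exactly one of them. By Hoeffding's inequality, a given pair is separated by fewer than $N/3$ of the sets with probability at most $e^{-N/18}\le b^{-2}$. So we can fix the sets so that every pair is separated at least $N/3$ times. Define

$$\phi(y)=\frac1N\sum_{a=1}^N(1-y_{U_a})(1-y_{[b]\setminus U_a}),\qquad \psi(x)=\frac1m\sum_{j=1}^m\phi(x^{(j)}).$$

If $y$ has at most one zero then $\phi(y)=0$, and otherwise $\phi(y)\in[1/3,1]$. Thus $\psi=0$ on the 1-inputs of $F_{m,b}$, and $\psi\in[\frac1{3m},1]$ on its 0-inputs. Also $\mathrm{wt}(\psi)\le4$.

**An approximator of small weight.** Let $\eta=2/(3m)$ and $D=\lceil3\sqrt m\rceil$. With $T_D$ the Chebyshev polynomial of degree $D$, put

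$$P=\frac{T_D(1+\eta-2\psi)}{T_D(1+\eta)}.$$

On 1-inputs $P=1$. On 0-inputs the argument in the numerator lies in $[-1,1]$, while $T_D(1+\eta)\ge1+D^2\eta\ge7$. So $P$ has error at most $1/7$.

Weight is subadditive and submultiplicative, and $\mathrm{wt}(1+\eta-2\psi)\le10$. The recurrence $T_{j+1}(z)=2zT_j(z)-T_{j-1}(z)$ then gives $W:=\mathrm{wt}(P)\le21^D=2^{O(\sqrt m)}$.

**Sparsification.** Every monomial of $P$ is a product of some of the $2Nm$ monomials $x^{(j)}_{U_a}$ and $x^{(j)}_{[b]\setminus U_a}$. The inputs therefore fall into at most $2^{2Nm}$ classes, on each of which all monomials of $P$ are constant.

Sample $K$ monomials of $P$ independently, with probabilities proportional to the absolute values of their coefficients. Give each the sign of its coefficient, multiply by $W$, and average. On a given class, the result differs from $P$ by more than $1/7$ with probability at most $2e^{-K/(98W^2)}$. Hence some sample of size $K=O(W^2Nm)=2^{O(\sqrt m)}\log b$ works on all classes. Its total error is at most $2/7<1/3$. ∎

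*Proof of Theorem 1.2.* Theorem 3.1 with $\tau=1$ and $\beta\to0$ gives $E(n,s)\le2s$. Theorem 1.1 with $k=n$ gives the second upper bound, and $E(n,s)\le n$ is trivial.

For the lower bounds, first assume $s\le2^{\sqrt n}$. Functions on fewer than $n$ variables are padded with dummy variables.

*Case 1: $L<2C_1$.* This includes all $s\le\log n$, and it suffices to prove $E(n,s)=\Omega(\min\{s,\log n\})$. If $s<2^{C_1}$, use $F_{1,2}$, which has sparsity $3\le s$. Otherwise use $F_{1,b}$ with $b=\min\{n,\lfloor2^{s/2^{C_1}}\rfloor\}\ge2$. Its approximate sparsity is at most $s$, and $\log(b+1)\ge\min\{\log n,s/2^{C_1}\}$.

*Case 2: $L\ge2C_1$.* Let $m=\lfloor(L/2C_1)^2\rfloor\ge1$ and $b=\lfloor n/m\rfloor$. Since $L\le2\sqrt n$, we have $m\le n/4$ and $b\ge4$. Claim 3.7 gives

$$\widetilde{\mathrm{spar}}(F_{m,b})\le2^{L/2}\log n\le(2^L-2)\log n=s,$$

while $\log\mathrm{spar}(F_{m,b})\ge m\log(n/m)=\Omega(L^2\log(2+n/L^2))$.

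Finally, at $s=2^{\sqrt n}$ we have $L=\Theta(\sqrt n)$, so $E(n,s)=\Omega(n)$. Monotonicity in $s$ covers larger $s$. ∎

**Example 3.8.** Let $a=\lceil\sqrt m\rceil$. The addressing function $\mathrm{Addr}_a(y,z)=z_y$, for $y\in\{0,1\}^a$ and $z\in\{0,1\}^{2^a}$, has degree $a+1$ and sparsity $3^a$. Put

$$f=F_{m,2}(x)\cdot\mathrm{Addr}_a(y,z).$$

Then $\deg(f)=O(m)$, $\mathrm{spar}(f)=3^{m+a}$ and $\log n\ge\sqrt m$. Multiplying an approximator of $F_{m,2}$ by the exact polynomial for $\mathrm{Addr}_a$ shows that $d=\log(2+\widetilde{\mathrm{spar}}(f))=O(\sqrt m)$.

Theorem 1.1 therefore gives the correct bound $\log\mathrm{spar}(f)=O(m)$. It also forces $d=\Omega(\sqrt m)$, so the right side of (1) is $\Omega(m^{3/2})$.

### 3.4 Implications for the AND Query Model

In the terminology of [KLMY21], the next claim bounds the fractional monotone block sensitivity of $f$ at the origin.

**Claim 3.9.** *There is a constant $C_2$ with the following property. Let $f$ be Boolean and let $d=\log(2+\widetilde{\mathrm{spar}}(f))$. Suppose a random set $B$ always satisfies $f(B)\ne f(\emptyset)$, and $\Pr[i\in B]\le1/\kappa$ for every $i$. Then $\kappa\le C_2d^2$.*

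*Proof.* Let $m=\lfloor\kappa/4\rfloor$. We may assume $m\ge1$. Take independent copies $B_1,\dots,B_m$ of $B$. For $u\in\{0,1\}^m$ put

$$X(u)=\bigcup_{j:u_j=1}B_j,\qquad h(u)=f(X(u)).$$

For every outcome of the sampling, $h$ has sensitivity $m$ at $0^m$.

A monomial $x_S$ becomes the function $\phi_S(u)=\mathbf 1[S\subseteq X(u)]$. We compute $\phi_S$ by an ordinary decision tree that repeats the following step. Let $i$ be the least element of $S$ not covered by a block $B_j$ for which $u_j$ has been queried and equals 1.

- If there is no such $i$, output 1.
- If no unqueried $j$ has $i\in B_j$, output 0.
- Otherwise query $u_j$ for the least unqueried $j$ with $i\in B_j$.

Suppose this tree has depth at least $t$. Then there are distinct indices $j_1,\dots,j_t$ and bits $v_1,\dots,v_t$ such that, for every $a\le t$, the element

$$i_a=\min\Big(S\setminus\bigcup_{a'<a,\ v_{a'}=1}B_{j_{a'}}\Big)$$

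exists and lies in $B_{j_a}$. Fix the indices and the bits. The element $i_a$ is determined by $B_{j_1},\dots,B_{j_{a-1}}$, which are independent of $B_{j_a}$. So all $t$ conditions hold with probability at most $\kappa^{-t}$. A union bound over the indices and bits gives

$$\Pr[\text{the tree for }\phi_S\text{ has depth}\ge t]\le(2m/\kappa)^t\le2^{-t}.$$

Let $Q=\sum q_Sx_S$ be a sparsest approximator of $f$, and take $t=\lceil d\rceil$. Since $Q$ has fewer than $2^t$ monomials, some outcome gives all their trees depth less than $t$. For this outcome, $\sum q_S\phi_S$ has degree less than $t$ and approximates $h$ within $1/3$. Theorem 2.1 gives $m\le C_0t^2$, and hence $\kappa=O(d^2)$. ∎

*Proof of Theorem 1.4.* We follow the greedy construction of [KLMY21]. Let $g$ be any nonconstant restriction of $f$. Its approximate sparsity is at most that of $f$.

Choose a uniformly random nonempty $A\in\mathcal M(g)$, and let $B\subseteq A$ be an inclusion-minimal nonempty member of $\mathcal M(g)$. Then $g(B)-g(\emptyset)$ equals the coefficient of $x_B$, which is nonzero. By Claim 3.9, some variable lies in $B$, and hence in $A$, with probability at least $1/(C_2d^2)$.

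Query this variable and recurse. An answer 0 removes at least a $1/(C_2d^2)$ fraction of the nonconstant monomials, and an answer 1 does not increase their number. We obtain an ordinary decision tree for $f$ with at most $1+C_2d^2\ln\mathrm{spar}(f)$ answers 0 on each path.

From any node, consider the path on which all further answers are 1. Binary search with $\lceil\log(n+1)\rceil$ AND queries finds the first variable on this path that equals 0, or shows that there is none [LM19]. Therefore

$$\mathrm D^{\wedge dt}(f)=O\big(d^2\log(2+\mathrm{spar}(f))\log n\big).$$

Theorem 1.1 gives (a), and the inequality $\widetilde{\mathrm{spar}}(f)\le\mathrm{spar}(f)$ gives (b). ∎

## 4 Exact vs. Approximate Weight

To control the coefficients as well as their number, we run the tosses on a polynomial. As in [CDL25], each step sets a variable to 0, sets it to 1, or differentiates with respect to it. No settling is needed.

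### 4.1 The Restriction Process for Weight

Keep $\beta$, $r$ and $\pi(\cdot)$ as in Section 3.1. For a polynomial $g=\sum_Ag_Ax_A$, let $\|g\|=\sum_A|g_A|r^{|A|}$.

> **Algorithm 2.** Start with $g=f$. For $i=1,\dots,n$, write $g=g_0+x_ig_1$, where $g_0$ and $g_1$ do not involve $x_i$. Toss for $i$ at frequency $p=r\|g_1\|/\|g\|$, and update $g$ as follows.
> - If $i$ is dropped, set $g\leftarrow g_0$.
> - If $i$ is kept with $c_i>0$, set $g\leftarrow g_1$.
> - If $i$ is kept with $c_i=0$, set $g\leftarrow g_0+g_1$.
>
> Output the set $M$ of kept variables and the costs $c$.

**Claim 4.1.** *The output is a priced restriction for $f$, and*

$$\log\|f\|\le\Big(1+\log\frac4\beta\Big)\,\mathbb E\,c(M).$$

*Proof.* We have $\|g\|=\|g_0\|+r\|g_1\|$. So the first update multiplies the norm by $1-p$, and the second multiplies it by $p/r\ge p$. The third occurs only when $p\ge1-\beta/2$, and then

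$$\frac{\|g_0+g_1\|}{\|g\|}\ge\frac pr-(1-p)\ge\frac{1-\beta/2}{1-\beta}-\frac\beta2\ge1 .$$

Thus $g$ stays nonzero and ends as a constant $\gamma\ne0$. Applying Claim 3.3 at each step gives

$$\log\|f\|\le\mathbb E\log|\gamma|+\log(4/\beta)\,\mathbb E\,c(M).$$

Let $F=\{i:c_i>0\}$. Substitutions and derivatives in distinct variables commute. Hence $\gamma$ is the coefficient of $x_F$ in the Boolean function obtained from $f$ by setting $M\setminus F$ to 1 and the variables outside $M$ to 0. This shows that $(M,c)$ is a priced restriction.

That coefficient is an alternating sum of $2^{|F|}$ Boolean values. So $\log|\gamma|\le|F|\le c(M)$, which completes the proof. ∎

### 4.2 Proof of Theorem 1.5

Let $K=\min\{\widetilde{\mathrm{spar}}(f),\widetilde{\mathrm{wt}}(f)\}$. Choose a $1/3$-approximator $Q=\sum q_Sx_S$ with $\sum_S\min\{1,|q_S|\}\le K$. Run Algorithm 2 and define

$$Z=\sum_{S\subseteq M}\min\{1,|q_S|\}\,2^{c(S)}=\sum_S\min\{1,|q_S|\}\prod_{i\in S}\xi_i .$$

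Each $\xi_i$ has expectation at most 1 given the earlier tosses, so $\mathbb EZ\le K$.

In a given run, put $t=\log(30Z+3)$. Then

$$\sum_{S\subseteq M,\ c(S)>t}\min\{1,|q_S|\}\le Z2^{-t}<\frac1{30}.$$

Every summand is below 1 and hence equals $|q_S|$. Claim 3.6 now gives $c(M)\le4C_0\log^2(30Z+3)$. The function $\log^2y$ is concave and increasing for $y\ge3$, so Jensen's inequality yields

$$\mathbb E\,c(M)\le4C_0\log^2(30K+3)=O(d^2).$$

By Claim 4.1, for every $\beta\in(0,1/2]$,

$$\log\sum_S|a_S|(1-\beta)^{|S|}=O\Big(d^2\log\frac4\beta\Big).$$

Take $\beta=\min\{1/2,d^2/k\}$. By (2),

$$\log\mathrm{wt}_{\le k}(f)\le2\beta k+O\big(d^2\log(4/\beta)\big)=O\big(d^2\log(2+k/d^2)\big).$$

For optimality, let $d\ge C_1$ and $k\ge d^2$. Take $m=\lfloor(d/C_1)^2\rfloor$ and $b=\lfloor k/m\rfloor\ge4$. The function $F_{m,b}$ has degree at most $k$, and its approximate weight is at most $2^d$ by Claim 3.7. Its coefficients are integers, so

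$$\log\mathrm{wt}_{\le k}(F_{m,b})\ge m\log(b+1)=\Omega\big(d^2\log(2+k/d^2)\big).\qquad∎$$
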